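\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{Optimal Adaptive Finite Element Methods without Nestedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth finite elements, and the finite element complexes built on them, have extra smoothness at vertices. Their spaces are therefore not nested under mesh refinement, and they fall outside the optimality theory of adaptive methods. It is shown here that nestedness is not needed. For linear Dirichlet problems with constant coefficients on bisection meshes in any dimension, every finite element method that is local, consistent and uniformly inf-sup stable converges with the optimal rate under D\"orfler marking. The result covers the unmodified Argyris element, smooth elements of every order and dimension, macroelements, the Hu--Zhang and divdiv elements, the MINI and barycentric Scott--Vogelius pairs, and the symmetric interior penalty method with any stable penalty. The proof rests on an algebra of mesh-dependent operators with boundedly many jumps, which is closed under inversion.
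\end{abstract}
\maketitle

\section{Introduction}
Finite element complexes provide stable conforming discretizations of plates, elasticity and incompressible flow. Chen and Huang~\cite{CH} derived whole families of such complexes in two dimensions from smooth scalar elements $\mathbb V_k(\T;\bs r)$, which Hu, Lin and Wu~\cite{HLW} constructed in every dimension. A typical member is the elasticity complex
\begin{equation}\label{eq:elas}
\PP_1\xrightarrow{\subset}{\rm Argy}_{k+2}\xrightarrow{\rm Air}{\rm HZ}_k\xrightarrow{\div}{\rm DG}_{k-1}\to 0,
\end{equation}
which links the Argyris and Hu--Zhang elements. When the solution is singular, the high order of these elements pays off only on adapted meshes.

Here the extra smoothness at vertices, which is inherent in such elements~\cite{HLWY}, becomes an obstacle. An Argyris function is in general not $C^2$ at the midpoint of an edge, so it leaves the space when that edge is bisected:
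$$
V_{\T}\not\subset V_{\T'}\quad\text{for a refinement $\T'$ of $\T$}.
$$
The theory of optimal convergence rates~\cite{BDD,Stev07,CKNS,Axioms} requires a quasi-orthogonality of successive discrete solutions. Feischl~\cite{Feischl} proved that it follows from uniform inf-sup stability if the spaces are nested, and this is the work closest to the present one. Otherwise it has been obtained case by case. One can enlarge the spaces until they are nested~\cite{CarHu,HuMa}, use special identities of the Crouzeix--Raviart and Morley elements~\cite{BMS,HSX}, or take a penalty parameter larger than stability requires~\cite{BN}. For an arbitrary stable penalty, Kreuzer and Georgoulis~\cite{KG} proved convergence without a rate.

We remove the nestedness assumption. Consider a method of the form
$$
U_\T\in V_\T,\qquad b(U_\T,w)+s_\T(U_\T,w)=(f,w)\quad\text{for all }w\in V_\T,
$$
in which the space $V_\T$ and the optional stabilization $s_\T$ are determined locally by the mesh and are consistent on polynomials. We prove in Theorem~\ref{th:main} that uniform inf-sup stability implies linear convergence of the adaptive algorithm. For a small marking parameter it also implies
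\begin{equation}\label{eq:opt}
\sup_{\ell\ge0}\,(\#\T_\ell-\#\T_0+1)^{\alpha}\,\eta_{\T_\ell}\le C\sup_{N\ge0}\,(N+1)^{\alpha}\min_{\#\T-\#\T_0\le N}\eta_\T
\end{equation}
for every $\alpha>0$. Thus the algorithm attains every rate that any sequence of bisection meshes attains. The estimator $\eta_\T$ consists of the residual and an indicator of smoothness. For the Argyris element and for the interior penalty method it is equivalent to the usual residual estimator, which may be used in its place. Table~\ref{tab} lists the main applications. To our knowledge, optimal rates were not known for these methods in their standard form.

\begin{table}[htp]
\centering
\caption{Methods covered by Theorem~\ref{th:main}.}\label{tab}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lll@{}}
\toprule
Problem & Method & Closest earlier optimality result\\
\midrule
polyharmonic & $\mathbb V_k(\T;\bs r)$ in $\mathbb R^n$, macroelements & enlarged Argyris spaces~\cite{CarHu}\\
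Stokes & MINI, barycentric Scott--Vogelius & nested pairs~\cite{Feischl}\\
mixed problems & Hu--Zhang in $\mathbb R^n$, divdiv in $\mathbb R^2$ & enlarged spaces in $\mathbb R^2$~\cite{HuMa}\\
Poisson & interior penalty, any stable penalty & large penalty~\cite{BN}\\
\bottomrule
\end{tabular}
\end{table}

In place of orthogonality we count how often the discrete solution can jump by more than $\eps$ as the mesh is refined. The operator families for which this count is bounded, together with that of their adjoints, form a $C^*$-algebra. Local interpolation operators belong to it by a square function estimate. Hence so does the discrete operator, and stability puts its inverse there too. Counting jumps is a device from ergodic theory~\cite{AR}, and algebras of approximation sequences are classical in stability theory~\cite{HRS}.

Section~\ref{sec:pre} reduces optimality to a bound on jumps, and Section~\ref{sec:tame} introduces the algebra. The main theorem is proved in Section~\ref{sec:local}. It is applied to smooth elements and finite element complexes in Section~\ref{sec:complex}, and to the interior penalty method in Section~\ref{sec:dg}.

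\section{Preliminaries on Adaptive Methods}\label{sec:pre}
\subsection{Bisection meshes}
Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected Lipschitz polyhedron. Let $\T_0$ be a triangulation satisfying the matching condition of~\cite{Stev08}, and let $\mathbb T$ be the set of its conforming refinements by newest vertex bisection. We write $\T\le\T'$ if $\T'$ refines $\T$. The set of all elements of all $\T'\ge\T$ is $\F(\T)$, and $\F=\F(\T_0)$. Constants hidden in $\lesssim$ never depend on the meshes in $\mathbb T$.

For $T\in\T$ put $h_T=|T|^{1/n}$ and $\omega^0_\T(T)=T$. The patch $\omega^{j+1}_\T(T)$ consists of the elements meeting $\omega^j_\T(T)$. We regard a patch both as a set of elements and as their union. For $K\in\T'\ge\T$ with $K\subset T$ we have $\omega^j_{\T'}(K)\subset\omega^j_\T(T)$.

The following facts are known~\cite{BDD,Stev08,CKNS,CNX}.
\begin{enumerate}
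\item[(M1)] Up to translation and dilation, $\F$ contains finitely many simplices. So the meshes are uniformly shape regular, and for each $j$ there are finitely many patches $\omega^j_\T(T)$ in the same sense.
\item[(M2)] If $\T\le\T'$, one can pass from $\T$ to $\T'$ within $\mathbb T$ by \emph{elementary bisections}, each of which bisects the elements around a single edge.
\item[(M3)] Two meshes $\T,\T'$ have a common refinement with at most $\#\T+\#\T'-\#\T_0$ elements.
\item[(M4)] If $\T_{j+1}$ is the coarsest refinement of $\T_j$ in which all elements of $\mathcal M_j\subset\T_j$ are bisected, then $\#\T_\ell-\#\T_0\lesssim\sum_{j<\ell}\#\mathcal M_j$.
\end{enumerate}
An elementary bisection is said to be \emph{at $K$} if $K$ is one of the bisected elements. Along a chain of bisections these $K$ are distinct.

\subsection{The adaptive algorithm}
Suppose that each mesh carries a discrete solution $U_\T$ in a Hilbert space $X$ and indicators $\eta_\T(T)\ge0$. Put $\eta_\T(\mathcal S)^2=\sum_{T\in\mathcal S}\eta_\T(T)^2$ and $\eta_\T=\eta_\T(\T)$. Given $0<\theta\le1$, the algorithm selects a set $\mathcal M_\ell\subset\T_\ell$ of minimal cardinality with
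$$
\eta_{\T_\ell}(\mathcal M_\ell)\ge\theta\,\eta_{\T_\ell},
$$
which is the marking of D\"orfler~\cite{Dorfler}. It then defines $\T_{\ell+1}$ as in (M4).

For a sequence $(x_k)$ in $X$, let $N_\eps(x_k)$ be the largest number of pairs $i_1<j_1\le i_2<j_2\le\cdots$ with $\|x_{j_\nu}-x_{i_\nu}\|_X>\eps$. We call these pairs $\eps$-jumps. We use three properties.
\begin{enumerate}
\item[(H1)] For $\T\le\T'$ there is $\mathcal R\subset\T$ with $\#\mathcal R\lesssim\#\T'-\#\T$ and
$$
\|U_{\T'}-U_\T\|_X\lesssim\eta_\T(\mathcal R),\qquad \eta_\T\le C_1\big(\eta_{\T'}+\eta_\T(\mathcal R)\big).
$$
\item[(H2)] For each $\T$ there are numbers $\gamma(K)$, $K\in\F(\T)$, with $\sum_K\gamma(K)^2\lesssim\eta_\T^2$ and
$$
\eta_{\T'}(\mathcal S)^2\lesssim\sum_{K\in\mathcal S}\gamma(K)^2+\|U_{\T'}-U_\T\|_X^2\quad\text{for all }\T'\ge\T,\ \mathcal S\subset\T'.
$$
\item[(H3)] For each $\eps>0$ there is $M(\eps)$ such that $N_{\eps\eta_\T}(U_{\T^k})\le M(\eps)$ for every sequence $\T\le\T^0\le\T^1\le\cdots$.
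\end{enumerate}

\begin{lemma}\label{lm:abstract}
Assume {\rm(H1)--(H3)}. For every $\theta$ there are $C$ and $\kappa<1$ such that
\begin{equation}\label{eq:lin}
\eta_{\T_{\ell+j}}\le C\kappa^j\eta_{\T_\ell}\quad\text{for all }\ell,j\ge0.
\end{equation}
If $\theta\le1/(2C_1)$, then \eqref{eq:opt} holds for every $\alpha>0$.
\end{lemma}
\begin{proof}
Write $U_\ell$ and $\eta_\ell$ for the quantities on $\T_\ell$. By (H1) and (H2),
\begin{equation}\label{eq:mono}
\eta_{\T'}\le C_0\eta_\T\quad\text{for }\T\le\T'.
\end{equation}

{\it Step 1. Linear convergence.} Fix $\eps$ and $N$, and let $M=M(\eps)$. Consider $M+1$ consecutive blocks of $N$ steps, starting at $\ell$. By (H3), on one block $[j,j+N]$ we have $\|U_k-U_j\|_X\le\eps\eta_\ell$ for all $k$. The sets $\mathcal M_k$ of this block are disjoint subsets of $\F(\T_j)$, so (H2) gives
$$
\theta^2\sum_{k=j}^{j+N-1}\eta_k^2\le\sum_{k=j}^{j+N-1}\eta_k(\mathcal M_k)^2\lesssim\eta_j^2+N\eps^2\eta_\ell^2.
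$$
By \eqref{eq:mono}, $\eta_{\ell+(M+1)N}^2\lesssim\theta^{-2}(N^{-1}+\eps^2)\eta_\ell^2$. For large $N$ and small $\eps$ we obtain $\eta_{\ell+(M+1)N}\le\eta_\ell/2$. With \eqref{eq:mono} this proves \eqref{eq:lin}.

{\it Step 2. Optimality.} This is the argument of~\cite{Stev07,CKNS}. Let $A<\infty$ be the supremum on the right of \eqref{eq:opt}, and suppose that $\eta_\ell>0$. There is a mesh $\T$ with $\eta_\T\le\eta_\ell/(2C_0C_1)$ and $\#\T-\#\T_0\lesssim(A/\eta_\ell)^{1/\alpha}$. Apply (H1) to $\T_\ell$ and its common refinement with $\T$ from (M3). Using \eqref{eq:mono}, we find $\eta_\ell\le2C_1\eta_\ell(\mathcal R)$. Hence $\#\mathcal M_\ell\le\#\mathcal R\lesssim(A/\eta_\ell)^{1/\alpha}$. Now (M4) and \eqref{eq:lin} give $\#\T_\ell-\#\T_0\lesssim(A/\eta_\ell)^{1/\alpha}$. Since also $\eta_\ell\lesssim\eta_0\le A$, the bound \eqref{eq:opt} follows.
\end{proof}

\begin{remark}\label{rm:equiv}
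Call $\tilde\eta$ \emph{locally equivalent} to $\eta$ if $\tilde\eta_\T(T)\lesssim\eta_\T(\omega_\T^j(T))$ and $\eta_\T(T)\lesssim\tilde\eta_\T(\omega_\T^j(T))$ for a fixed $j$. Then $\tilde\eta$ inherits (H1)--(H3). One adds $j$ layers to $\mathcal R$, and replaces $\gamma(K)^2$ by the sum of $\gamma(K')^2$ over the boundedly many $K'$ that lie in $\omega^j_{\T'}(K)$ for some $\T'\ge\T$.
\end{remark}

\section{Tame Families of Operators}\label{sec:tame}
In this section $A=(A_\T)_{\T\in\mathbb T}$ denotes a family of bounded linear operators on $X$.

\begin{definition}
The family $A$ is \emph{tame} if $\sup_\T\|A_\T\|<\infty$ and, for each $\eps>0$, there is $M_A(\eps)$ such that
$$
N_\eps(A_{\T^k}x)\le M_A(\eps),\qquad N_\eps(A^*_{\T^k}x)\le M_A(\eps)
$$
for all $\|x\|_X\le1$ and all sequences $\T^0\le\T^1\le\cdots$.
\end{definition}

The vector $x$ may also vary with $k$.

\begin{lemma}\label{lm:apply}
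Let $A$ be tame with $\|A_\T\|\le a$, let $\|y_k\|_X\le1$, and let $\delta=\eps/(4a)$. For every increasing sequence of meshes,
$$
N_\eps(A_{\T^k}y_k)\le N_\delta(y_k)+\big(N_\delta(y_k)+1\big)M_A(\eps/2).
$$
\end{lemma}
\begin{proof}
Put $k_0=0$, and let $k_{\nu+1}$ be the first $k>k_\nu$ with $\|y_k-y_{k_\nu}\|_X>\delta$. This splits the indices into at most $N_\delta(y_k)+1$ intervals. In a chain of $\eps$-jumps, at most $N_\delta(y_k)$ pairs have their ends in different intervals. A pair inside the interval starting at $k_\nu$ is an $\eps/2$-jump of $(A_{\T^k}y_{k_\nu})_k$.
\end{proof}

\begin{theorem}\label{th:algebra}
Constant families are tame. Sums, products, adjoints and uniform limits of tame families are tame. If $A$ is tame and $\sup_\T\|A_\T^{-1}\|<\infty$, then $A^{-1}$ is tame.
\end{theorem}
\begin{proof}
Constants and adjoints are immediate. An $\eps$-jump of a sum is an $\eps/2$-jump of one summand. Products are covered by Lemma~\ref{lm:apply}, applied to $AB$ and to $B^*A^*$. If $\sup_\T\|A_\T-B_\T\|\le\eps/4$, then an $\eps$-jump for $A$ or $A^*$ is an $\eps/2$-jump for $B$ or $B^*$. This handles limits.

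Finally, for small $c>0$ we have $\sup_\T\|1-cA_\T^*A_\T\|<1$. So the series
$$
A^{-1}=c\sum_{j\ge0}(1-cA^*A)^jA^*
$$
converges uniformly.
\end{proof}

Tameness can be checked one bisection at a time.

\begin{lemma}\label{lm:criterion}
Let $a_K,a_K'$, $K\in\F$, be seminorms on $X$ with $\sum_K\big(a_K(v)^2+a_K'(v)^2\big)\lesssim\|v\|_X^2$. Suppose that
$$
\big|((A_{\T'}-A_\T)v,w)_X\big|\lesssim a_K(v)\,a'_K(w)
$$
for every elementary bisection $\T\to\T'$ at $K$. Then $A$ is tame.
\end{lemma}
\begin{proof}
For arbitrary $\T\le\T'$, (M2) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:block}
\|(A_{\T'}-A_\T)v\|_X^2\lesssim\sum_{K\in\F(\T)\setminus\F(\T')}a_K(v)^2 .
\end{equation}
Taking $\T=\T_0$ shows that $A$ is uniformly bounded. In a chain of jumps the index sets in \eqref{eq:block} are disjoint, so a unit vector has $O(\eps^{-2})$ jumps of size $\eps$. The hypothesis is symmetric in $A$ and $A^*$.
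\end{proof}

\section{Local Finite Element Methods}\label{sec:local}
\subsection{The problem and the assumptions}
Let $X=\prod_iH_0^{m_i}(\Omega;\mathbb X_i)$ be a finite product. Here the $\mathbb X_i$ are Euclidean spaces, $H^0_0=L^2$, and $m=\max_im_i\ge1$. Put
$$
(v,w)_X=\sum_i(\nabla^{m_i}v_i,\nabla^{m_i}w_i),\qquad
b(v,w)=\sum_{i,j}(A_{ji}\nabla^{m_i}v_i,\nabla^{m_j}w_j),
$$
with constant tensors $A_{ji}$. No symmetry is assumed. For components with $m_i=0$, the form $b$ may also contain the term $\int_\Omega v_i\cdot\int_\Omega w_i$, which serves to normalize a pressure. We assume that $b$ induces an isomorphism $X\to X'$, and seek $u\in X$ with
$$
b(u,w)=(f,w)\quad\text{for all }w\in X,
$$
where $f_j\in L^2$, and $f_j=0$ if $m_j=0$. The corresponding differential operators are $\mathcal L_jv=(-\div)^{m_j}\sum_iA_{ji}\nabla^{m_i}v_i$.

Write $\PP=\prod_i\PP_{m_i}\otimes\mathbb X_i$, where $\PP_k$ denotes the polynomials of degree at most $k$. Let $\|\cdot\|_{X,\omega}$ be the seminorm obtained by integrating over $\omega$ only. On a patch $\omega$ around an element $T$ we also use
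$$
\tn{v}_\omega^2=\sum_i\sum_{a\le m_i}h_T^{2(a-m_i)}\|\nabla^av_i\|_\omega^2 .
$$

To include macroelements, we allow each $\T$ to be subdivided into a triangulation $\T^*$, whose simplices we call \emph{cells}. The space $V_\T=\prod_iV_{\T,i}\subset X$ consists of functions that are polynomials of degree at most $\bar p\ge m$ on each cell. Let $\Pi_S$ be the $L^2(S)$-projection onto $\PP_{\bar p}$. Derivatives of discrete functions are taken cellwise.

Fix integers $p_i\ge m_i$ and $t_i\ge m_i+m-1$. Call $v$ \emph{regular} on a set if each $v_i$ is $C^{t_i}$ and piecewise of degree at most $p_i$ there. For $v\in V_\T$ and $T\in\T$ define
\begin{align}
\mu_\T(v,T)^2&=\sum_i\Big(h_T^{2(p_i+1-m_i)}\|\nabla^{p_i+1}v_i\|_T^2+\sum_{F\subset T}\sum_{a=m_i}^{t_i}h_T^{2(a-m_i)+1}\|[\nabla^av_i]\|_F^2\Big),\notag\\
\eta_\T(v,T)^2&=\mu_\T(v,T)^2+\sum_{m_j\ge1}h_T^{2m_j}\|f_j-\mathcal L_jv\|_T^2+\sum_{m_j=0}h_T^2\|\nabla\mathcal L_jv\|_T^2.\label{eq:eta}
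\end{align}
Here $F$ runs over the facets of $\T^*$ not on $\partial\Omega$, and $[\cdot]$ is the jump. For a set of elements we sum the squares. Let $\eta^0_\T$ be \eqref{eq:eta} with $f=0$. This seminorm vanishes on $\PP$, and under (V1) below inverse estimates give
\begin{equation}\label{eq:inv}
|\eta_\T(v+w,T)-\eta_\T(v,T)|\le\eta^0_\T(w,T)\lesssim\min_{q\in\PP}\|w-q\|_{X,\omega^1_\T(T)} .
\end{equation}

We make five assumptions, with a fixed $L\ge1$.
\begin{enumerate}
\item[(V1)] \emph{Locality.} There is a componentwise linear projection $I_\T:L^2\to V_\T$ such that $I_\T v|_T$ depends only on $\Pi_Sv$ for the cells $S\subset\omega^L_\T(T)$. This local operator and the cells of $T$ are determined by the patch $\omega^L_\T(T)$ and by which of its facets lie on $\partial\Omega$. The rule is invariant under translations and dilations.
\item[(V2)] \emph{Reproduction.} Let $K\in\T'\ge\T$. Then $I_{\T'}v=v$ on $K$ if $v\in V_\T$ is regular on $\omega^L_{\T'}(K)$. The same holds for $v\in\PP$ if this patch does not meet $\partial\Omega$.
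\item[(V3)] \emph{Means.} If $m_i=0$, then $\int_\Omega(I_\T v)_i=\int_\Omega v_i$.
\item[(V4)] \emph{Stabilization.} We have $s_\T=\sum_{T\in\T}s_T$, where $s_T(v,w)$ is affine in $v$ and linear in $w$. It depends only on $v$ and $w$ on $\omega=\omega^L_\T(T)$, is the same for all meshes with this patch, and satisfies
$$
|s_T(v,w)|\lesssim\eta_\T(v,\omega)\min_{q\in\PP}\|w-q\|_{X,\omega}.
$$
\item[(V5)] \emph{Stability.} If $s^0_\T$ is the bilinear part of $s_\T$, then
$$
\|v\|_X\lesssim\sup_{0\ne w\in V_\T}\frac{b(v,w)+s_\T^0(v,w)}{\|w\|_X}\quad\text{for all }v\in V_\T.
$$
\end{enumerate}
A Galerkin method has $s_\T=0$. In general, replacing $v$ by $cv$ and letting $c\to\infty$ shows that $s_T^0$ satisfies the bound in (V4) with $\eta^0_\T$. By (M1) and (V1), only finitely many local configurations occur up to scaling. We will use the equivalence of norms on them without further comment.

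Let $U_\T\in V_\T$ solve $b(U_\T,w)+s_\T(U_\T,w)=(f,w)$ for all $w\in V_\T$, and put $\eta_\T(T)=\eta_\T(U_\T,T)$.

\subsection{A square function estimate}
For $K\in\T$ put $\omega_K=\omega_\T^{3L+2}(K)$ and $\omega_K^+=\omega_\T^{4L+2}(K)$. Let $\mathcal S_K$ be the set of all cells of $\T$ or $\T'$ in $\omega^+_K$, where $\T$ runs over the meshes containing $K$ and $\T\to\T'$ over the elementary bisections at $K$. If one of these patches meets $\partial\Omega$, add to $\mathcal S_K$ a regular simplex outside $\Omega$, of size comparable to $h_K$ and at distance $O(h_K)$ from $K$.

The set $\mathcal S_K$ has boundedly many members. They are shape regular, have size comparable to $h_K$, and lie in a ball $B_K$ of radius $O(h_K)$. Extend functions by zero outside $\Omega$, and define
$$
\beta^a_K(g)^2=h_K^{-2a}\min_{q\in\PP_a}\sum_{S\in\mathcal S_K}\|\Pi_Sg-q\|_S^2,\qquad 0\le a\le m.
$$
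The next estimate is a variant of Dorronsoro's inequality~\cite{Dorr}.

\begin{lemma}\label{lm:bessel}
For $g\in H^a(\mathbb R^n)$ we have $\sum_{K\in\F}\beta_K^a(g)^2\lesssim\|\nabla^ag\|^2$.
\end{lemma}
\begin{proof}
Fix a dyadic $h$, and sum first over those $K$ with $h/2<h_K\le h$. Their balls have bounded overlap. Write $g=g_1+g_2$, where $\hat g_1$ is the part of the Fourier transform in $|\xi|\le1/h$. The Bramble--Hilbert lemma on $B_K$ gives
$$
\sum\beta^a_K(g_1)^2\lesssim h^2\|\nabla^{a+1}g_1\|^2.
$$

Let $E^2=\sum_{K,S}\|\Pi_Sg_2\|_S^2$ and $w=\sum_{K,S}\Pi_Sg_2$, each term being zero outside $S$. Inverse estimates give $\|w(\cdot+y)-w\|^2\lesssim\min(1,|y|/h)E^2$. Integrating against $|y|^{-n-1/2}$ yields $\||\xi|^{1/4}\hat w\|\lesssim h^{-1/4}E$. Since $E^2=(g_2,w)$, we get $E\lesssim h^{-1/4}\||\xi|^{-1/4}\hat g_2\|$.

Taking $q=0$ for $g_2$, we conclude that
$$
\sum_{h/2<h_K\le h}\beta_K^a(g)^2\lesssim\int\min\{(h|\xi|)^2,(h|\xi|)^{-1/2}\}\,|\xi|^{2a}|\hat g|^2\,{\rm d}\xi .
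$$
The sum of the minima over dyadic $h$ is bounded.
\end{proof}

For $v\in X$ put $\beta_K(v)^2=\sum_i\beta_K^{m_i}(v_i)^2$ and $\beta_K'(v)^2=\sum_i\beta^0_K(\nabla^{m_i}v_i)^2$. Then
\begin{equation}\label{eq:bessel}
\sum_{K\in\F}\big(\beta_K(v)^2+\beta_K'(v)^2\big)\lesssim\|v\|_X^2 .
\end{equation}

\subsection{The effect of one bisection}
Throughout this subsection $K\in\T$, and $\T\to\T'$ is an elementary bisection at $K$. We write $I=I_\T$, $I'=I_{\T'}$ and $D=I'-I$, and let $J$ stand for either $I$ or $I'$. Statements involving only $I$ hold for every $K\in\T$.

By (V1), $Dv$ vanishes outside $\omega^{L+1}_\T(K)$. By (V3) for $m_i=0$, and by the boundary conditions otherwise,
\begin{equation}\label{eq:mean}
\int_\Omega\nabla^{m_i}(Dv)_i=0\quad\text{for all }i.
\end{equation}
In particular the normalization term in $b$ vanishes if one argument is $Dv$. In the difference $s_{\T'}(I'v,I'w)-s_\T(Iv,Iw)$, all terms with $T$ outside $\omega^{2L+1}_\T(K)$ cancel.

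\begin{lemma}\label{lm:local}
For $v\in X$ there is $q\in\PP$ such that, for both choices of $J$,
\begin{equation}\label{eq:local}
\tn{Jv-q}_{\omega_K}\lesssim\beta_K(v).
\end{equation}
Consequently $\tn{Dv}_{\omega_K}\lesssim\beta_K(v)$, and
\begin{equation}\label{eq:D}
|(Dv,w)_X|\lesssim\beta_K(v)\beta'_K(w)\quad\text{for all }w\in X.
\end{equation}
\end{lemma}
\begin{proof}
Let $q$ attain the minima in $\beta_K(v)$. If $\omega_K^+$ does not meet $\partial\Omega$, then $Jv-q=J(v-q)$ on $\omega_K$ by (V2), and \eqref{eq:local} follows from (V1). Otherwise $v=0$ on the exterior simplex in $\mathcal S_K$, whence $h_K^{-m_i}\|q_i\|_{B_K}\lesssim\beta_K(v)$. Then \eqref{eq:local} holds with $q$ replaced by $0$.

By \eqref{eq:mean}, we may subtract any constant $c_i$ from $\nabla^{m_i}w_i$ in $(Dv,w)_X$. On $\omega_K$ write $Dv=(I'v-q)-(Iv-q)$. Each of the two terms is piecewise polynomial on cells $S\in\mathcal S_K$, so only the projections $\Pi_S(\nabla^{m_i}w_i-c_i)$ contribute. This gives \eqref{eq:D}.
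\end{proof}

We extend the discrete operator to all of $X$ by
$$
(\mathbb A_\T v,w)_X=b(Iv,Iw)+s^0_\T(Iv,Iw)+(v-Iv,w-Iw)_X.
$$

\begin{lemma}\label{lm:tame}
The families $(I_\T)$ and $(\mathbb A_\T^{-1})$ are tame.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:bessel}, \eqref{eq:D} and Lemma~\ref{lm:criterion}. By (V4), \eqref{eq:inv} and \eqref{eq:local},
$$
|s^0_{\T'}(I'v,I'w)-s^0_\T(Iv,Iw)|\lesssim\beta_K(v)\beta_K(w).
$$
So the middle term of $\mathbb A_\T$ is tame by Lemma~\ref{lm:criterion}. The other two are tame by Theorem~\ref{th:algebra}.

The form of $\mathbb A_\T$ is block diagonal for the splitting $X=V_\T\oplus\ker I$, and $I$ is uniformly bounded. Thus (V5) gives $\|\mathbb A_\T^{-1}\|\lesssim1$, and Theorem~\ref{th:algebra} applies once more.
\end{proof}

Property (H3) measures jumps against the estimator on a given mesh. Fix such a mesh $\T_\circ$, put $U=U_{\T_\circ}$, and write $\hat\omega_T=\omega^{4L+3}_{\T_\circ}(T)$. For $\T\ge\T_\circ$ define the residual $\rho_\T\in X$ of the transferred solution $IU$ by
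$$
(\rho_\T,w)_X=(f,Iw)-b(IU,Iw)-s_\T(IU,Iw).
$$
Then $\rho_{\T_\circ}=0$, and the definitions give
\begin{equation}\label{eq:rep}
U_\T=I_\T U+\mathbb A_\T^{-1}\rho_\T .
\end{equation}

\begin{lemma}\label{lm:gamma}
There are numbers $\gamma(K)$, $K\in\F(\T_\circ)$, such that
\begin{equation}\label{eq:gamma}
\sum_{K\subset T}\gamma(K)^2\lesssim\eta_{\T_\circ}(\hat\omega_T)^2\quad\text{for }T\in\T_\circ,
\end{equation}
and such that, for $K\in\T\ge\T_\circ$ and $w\in X$,
\begin{align}
\eta(JU,\omega_\T^{3L+1}(K))+\tn{DU}_{\omega_K}&\lesssim\gamma(K),\label{eq:g1}\\
|(DU,w)_X|&\lesssim\gamma(K)\beta_K'(w),\label{eq:g2}\\
|(\rho_{\T'}-\rho_\T,w)_X|&\lesssim\gamma(K)\beta_K(w).\label{eq:g3}
\end{align}
In \eqref{eq:g1}, $\eta$ refers to the mesh of $J$.
\end{lemma}
\begin{proof}
{\it Step 1. Definition of $\gamma$.} Let $T\in\T_\circ$. By equivalence of norms modulo the kernel of $\mu$, there is $q_T\in V_{\T_\circ}$ with
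$$
\mu_{\T_\circ}(q_T,\hat\omega_T)=0,\qquad\tn{U-q_T}_{\hat\omega_T}\lesssim\mu_{\T_\circ}(U,\hat\omega_T).
$$
The cells around any point are connected through facets, so $q_T$ is regular on $\omega^{4L+2}_{\T_\circ}(T)$. Let $\chi_T$ be a smooth function on $\bar\Omega$ that equals $1$ on this patch, vanishes outside $\hat\omega_T$, and satisfies $|\nabla^a\chi_T|\lesssim h_T^{-a}$. Put
$$
z_T=\chi_T(U-q_T)\in X,\qquad
r_T^2=\sum_{m_j\ge1}h_T^{2m_j}|f_j-\mathcal L_jq_T|^2+\sum_{m_j=0}h_T^2|\nabla\mathcal L_jq_T|^2 .
$$
The product rule and inverse estimates give $\|z_T\|_X+\|r_T\|_{\hat\omega_T}\lesssim\eta_{\T_\circ}(\hat\omega_T)$. For $K\subset T$ define
$$
\gamma(K)^2=\beta_K(z_T)^2+(h_K/h_T)^2\|r_T\|^2_{B_K\cap\hat\omega_T}.
$$
The first terms are summed by \eqref{eq:bessel}. The second terms are summed by a geometric series, since balls $B_K$ of comparable size have bounded overlap. This proves \eqref{eq:gamma}.

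{\it Step 2. Proof of \eqref{eq:g1} and \eqref{eq:g2}.} We have $\omega_K^+\subset\omega^{4L+2}_{\T_\circ}(T)$. By (V1) and (V2), $Jq_T=q_T$ and $JU=q_T+Jz_T$ on $\omega_K$. Thus $DU=Dz_T$, and Lemma~\ref{lm:local} gives the bounds on $DU$.

On $\omega_\T^{3L+1}(K)$ the indicator $\mu$ of $Jq_T$ vanishes, and its volume residual is bounded by the second term of $\gamma(K)$. Adding $Jz_T$ changes $\eta$ by $O(\beta_K(z_T))$, by \eqref{eq:inv} and \eqref{eq:local}.

{\it Step 3. Proof of \eqref{eq:g3}.} Write
\begin{align*}
(\rho_{\T'}-\rho_\T,w)_X={}&\big[(f,Dw)-b(IU,Dw)\big]-b(DU,I'w)\\
&-\big[s_{\T'}(I'U,I'w)-s_\T(IU,Iw)\big].
\end{align*}
The last bracket is $O(\gamma(K)\beta_K(w))$ by (V4), \eqref{eq:g1} and \eqref{eq:local}. By \eqref{eq:mean}, $b(DU,I'w)=b(DU,I'w-q)$ for every $q\in\PP$. So the middle term obeys the same bound.

Consider a component with $m_j\ge1$ in the first bracket, and integrate by parts on the cells of $\T$. The volume terms pair $f_j-\mathcal L_jIU$ with $(Dw)_j$. The facet terms pair jumps of $\nabla^{m_i+a}(IU)_i$ with $\nabla^{m_j-1-a}(Dw)_j$, where $0\le a<m_j$. There are no terms on $\partial\Omega$. Since $m_i+a\le t_i$, the trace inequality bounds the sum by a constant times
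\begin{equation}\label{eq:res}
\eta_\T(IU,\omega^{L+1}_\T(K))\,\tn{Dw}_{\omega_K}\lesssim\gamma(K)\beta_K(w).
\end{equation}

A component with $m_j=0$ contributes $-(\mathcal L_jIU-c,(Dw)_j)$, with an arbitrary constant $c$ by \eqref{eq:mean}. On $\omega^{L+1}_\T(K)$, the distance of $\mathcal L_jIU$ from the constants is bounded by its scaled gradient and its scaled jumps. Both are controlled by $\eta$, so \eqref{eq:res} bounds this term too.
\end{proof}

\subsection{Optimal convergence}
We can now prove the main result.

\begin{theorem}\label{th:main}
Assume {\rm(V1)--(V5)}. Let the adaptive algorithm be driven by the estimator \eqref{eq:eta}, or by a locally equivalent one. Then the linear convergence \eqref{eq:lin} holds for every $0<\theta\le1$. Moreover there is $\theta_*>0$ such that, for $\theta\le\theta_*$, the optimality \eqref{eq:opt} holds for every $\alpha>0$.
\end{theorem}
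\begin{proof}
By Lemma~\ref{lm:abstract} and Remark~\ref{rm:equiv}, it suffices to verify (H1)--(H3), with $\T_\circ$ as the coarse mesh. Let $\T_\circ\le\T\le\T'$ be arbitrary. Sum \eqref{eq:g2} and \eqref{eq:g3} along elementary bisections and use \eqref{eq:bessel}. This gives
\begin{equation}\label{eq:var}
\|I_{\T'}U-I_\T U\|_X^2+\|\rho_{\T'}-\rho_\T\|_X^2\lesssim\sum_{K\in\F(\T)\setminus\F(\T')}\gamma(K)^2 .
\end{equation}

{\it Property} (H1). Let $\mathcal R\subset\T_\circ$ be the union of the patches $\hat\omega_T$ with $T\in\T_\circ\setminus\T$. Then $\#\mathcal R\lesssim\#\T-\#\T_\circ$. By \eqref{eq:rep}, \eqref{eq:gamma} and \eqref{eq:var} for the pair $\T_\circ\le\T$,
$$
\|U_\T-U\|_X\lesssim\|I_\T U-U\|_X+\|\rho_\T\|_X\lesssim\eta_{\T_\circ}(\mathcal R).
$$
The two meshes have the same cells around each $T\in\T_\circ\setminus\mathcal R$. Inverse estimates therefore give $\eta_{\T_\circ}(\T_\circ\setminus\mathcal R)\lesssim\eta_\T+\|U_\T-U\|_X$. This proves the second inequality of (H1).

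{\it Property} (H2). We have $U_\T=I_\T U+I_\T(U_\T-U)$. Apply \eqref{eq:g1} to the first term. Apply \eqref{eq:inv} and the uniform boundedness of $I_\T$ to the second.

{\it Property} (H3). Take an increasing sequence of refinements $\T^k$ of $\T_\circ$. By \eqref{eq:gamma} and \eqref{eq:var}, we have $\|\rho_{\T^k}\|_X\lesssim\eta_{\T_\circ}$. Moreover both $(I_{\T^k}U)$ and $(\rho_{\T^k})$ have $O(\eps^{-2})$ jumps of size $\eps\eta_{\T_\circ}$, for every $\eps>0$. By Lemmas~\ref{lm:apply} and~\ref{lm:tame}, the number of such jumps of $(\mathbb A_{\T^k}^{-1}\rho_{\T^k})$ is bounded in terms of $\eps$. Now (H3) follows from \eqref{eq:rep}.
\end{proof}

The estimator lies between the error and a best local approximation error, so Theorem~\ref{th:main} yields every rate allowed by the latter. Let $Q_k$ be the $L^2$-projection onto the space $\PP_k(\T)$ of discontinuous piecewise polynomials.

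\begin{lemma}\label{lm:error}
Under {\rm(V1)--(V5)},
$$
\|u-U_\T\|_X^2\lesssim\eta_\T^2\lesssim\sum_{T\in\T}\Big(\min_q\tn{u-q}^2_{\omega^{L+1}_\T(T)}+\sum_jh_T^{2m_j}\|f_j-Q_{\bar p}f_j\|_T^2\Big),
$$
where $q$ runs over the functions in $V_\T$ with $\mu_\T(q,T)=0$.
\end{lemma}
\begin{proof}
Take $\T_\circ=\T$ and refinements $\T^k$ whose mesh size tends to zero. By uniform boundedness, (V2) and the density of smooth functions of compact support, $I_{\T^k}w\to w$ for all $w\in X$. By (V4), \eqref{eq:local} and \eqref{eq:g1}, the stabilization term in $(\rho_{\T^k},w)_X$ is bounded by a constant times $\sum_{K\in\T^k}\gamma(K)\beta_K(w)$, which tends to zero. Hence $(\rho_{\T^k},w)_X\to b(u-U_\T,w)$. Since $\|\rho_{\T^k}\|_X\lesssim\eta_\T$, the first inequality follows.

By (V4) and (V5), $\|U_\T-I_\T u\|_X\lesssim\|u-I_\T u\|_X+\eta_\T(I_\T u,\T)$. By \eqref{eq:inv}, $\eta_\T$ obeys the same bound. For $q$ as in the statement, $I_\T u-q=I_\T(u-q)$ is controlled on $\omega^1_\T(T)$ by (V1). It remains to bound $\eta_\T(q,T)$, which consists of volume terms only. For $m_j\ge1$ this is the standard estimate with a bubble function on each cell~\cite{Verfurth}. For $m_j=0$ it is an inverse estimate, because $\mathcal L_ju$ is constant.
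\end{proof}

\section{Smooth Elements and Finite Element Complexes}\label{sec:complex}
For an element given by degrees of freedom (DoFs), the projection in (V1) is a nodal one. Evaluate the DoFs on each face from $\Pi_Sv$ on one cell $S$ containing that face, say the cell with the lexicographically smallest barycenter. On boundary faces, project them onto the values permitted by the boundary conditions.

To enforce (V3), suppose that for each $T$ and each constant $c$ the space contains a locally determined function $\phi_T(c)$ with integral $c$, supported near $T$ and linear in $c$. Then it suffices to add $\sum_T\phi_T\big(\int_T(v-I_\T v)\big)$ to $I_\T v$.

\subsection{Smooth elements in any dimension}
Let $\bs r=(r_0,\dots,r_{n-1})$ and $k$ satisfy
$$
r_\ell\ge\max\{2r_{\ell+1},r_{\ell+1}\},\qquad r_{n-1}\ge m-1,\qquad k\ge\max\{2r_0+1,m\}.
$$
The space $\mathbb V_k(\T;\bs r)$ of~\cite{CH,HLW} consists of the functions in $\PP_k(\T)$ whose derivatives up to order $r_\ell$ are single-valued on every $\ell$-face. The boundary conditions need some care here, so we construct the projection in full.

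\begin{lemma}\label{lm:smooth}
The spaces $V_\T=\mathbb V_k(\T;\bs r)\cap H^m_0(\Omega)$ satisfy {\rm(V1)} and {\rm(V2)} with $p=k$ and $t=\max\{r_0,2m-1\}$.
\end{lemma}
\begin{proof}
For an $\ell$-face $G$ with $\ell<n$, let $\mathcal I_G\subset\PP_k$ consist of the polynomials whose derivatives up to order $r_\ell$ vanish on $G$. In an element $T\supset G$, it is spanned by the Bernstein polynomials $\lambda^\alpha$, $|\alpha|=k$, whose nodes lie outside the tube $D(G)=\{\alpha:\sum_{i\notin G}\alpha_i\le r_\ell\}$. If neither of the faces $G,G'\subset T$ contains the other, the conditions on $\bs r$ and $k$ give
\begin{equation}\label{eq:tube}
D(G)\cap D(G')\subset D(G\cap G'),\qquad D(\varnothing):=\varnothing .
\end{equation}
This is the lattice decomposition used in~\cite{CH,HLW}.

Call a polynomial \emph{admissible at $G$} if it is divisible by $l_F^m$ for every boundary facet $F\supset G$, where $l_F=0$ is the equation of $F$. Define $\pi_G:\PP_k\to\PP_k$ as follows. Expand in the variables normal to $G$, drop the normal degrees above $r_\ell$, and project each remaining homogeneous part onto the admissible ones. The projection acts on the normal variables only. Then $\pi_Gw$ is admissible, $\pi_Gw-w\in\mathcal I_G$ for admissible $w$, and $\pi_G\mathcal I_{G'}\subset\mathcal I_{G'}$ for $G'\subset G$.

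Given $v$, we choose polynomials $w_G$, admissible at $G$, in order of increasing dimension. We maintain that every element has a polynomial $w$ with $w-w_G\in\mathcal I_G$ for all its faces treated so far. At the face $G$ we require
\begin{equation}\label{eq:compat}
w_G-w_{G'}\in\mathcal I_G+\mathcal I_{G'}\quad\text{for all }G'\subsetneq G.
\end{equation}
The polynomial $\pi_Gw$, for $w$ taken from any element containing $G$, satisfies \eqref{eq:compat}, because each $w_{G'}$ is admissible at $G$. Among all admissible solutions take the one nearest to $\Pi_Sv$ in $L^2(S)/\mathcal I_G$, where $S$ is the element selected for $G$.

For any element containing $G$, the Bernstein coefficients of $w_G-w$ vanish on $D(G)\cap D(G')$ for all previously treated faces $G'$ of that element. This follows from \eqref{eq:tube} and \eqref{eq:compat}. So we may replace the coefficients of $w$ on $D(G)$ by those of $w_G$, and continue.

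Finally let $I_\T v|_T$ be the polynomial nearest to $\Pi_Tv$ that is congruent to $w_G$ modulo $\mathcal I_G$ for all proper faces $G$ of $T$. The result lies in $V_\T$. Each step is linear, local, and invariant under scaling. If $v$ is piecewise in $\PP_k$ and has the required smoothness and boundary values on $\omega^1_\T(T)$, every step reproduces its data. This proves (V1) and (V2).
\end{proof}

\begin{corollary}
The conclusions of Theorem~\ref{th:main} hold for the Galerkin method for $(-\Delta)^mu=f$, $u\in H^m_0(\Omega)$, with any of the spaces of Lemma~\ref{lm:smooth} in any dimension.
\end{corollary}

\begin{example}[Argyris element]
Let $n=m=2$, $\bs r=(2,1)$ and $k\ge5$. Then $t=3$. By inverse estimates on the edges, \eqref{eq:eta} is equivalent to the standard indicator
$$
h_T^4\|f-\Delta^2U_\T\|_T^2+h_T\|[\partial_n^2U_\T]\|^2_{\partial T\cap\Omega}+h_T^3\|[\partial_n^3U_\T]\|^2_{\partial T\cap\Omega}.
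$$
So the usual adaptive Argyris method is optimal, without the additional DoFs of~\cite{CarHu}.
\end{example}

\begin{example}[Macroelements and reduced elements]
Let $p$ be the largest degree for which $\PP_p$ is contained in the shape function space, and take $t\ge\max\{p,2m-1\}$. A regular function on a patch is then a single polynomial in $\PP_p$, which the nodal projection reproduces. Hence the theorem covers the Hsieh--Clough--Tocher element with $p=t=3$, and the Bell element with $p=t=4$.
\end{example}

\subsection{Stokes pairs}
Take $X=H_0^1(\Omega;\mathbb R^n)\times L^2(\Omega)$ and
$$
b\big((u,\pi),(v,q)\big)=(\nabla u,\nabla v)-(\pi,\div v)+(\div u,q)+\int_\Omega\pi\int_\Omega q .
$$
For $s_\T=0$, the usual inf-sup condition on pressures with mean zero implies (V5).

\begin{example}
The MINI element~\cite{ABF} and the Scott--Vogelius pairs of degree $k\ge n$ on barycentric refinements~\cite{GN} are uniformly stable on shape regular meshes. Their nodal projections satisfy (V1)--(V3), with $p_i=t_i$ the largest complete degrees. So Theorem~\ref{th:main} applies to both.

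It also applies to the smooth pairs $\mathbb V_k(\bs r)^2\times\mathbb V_{k-1}(\bs r-1)$ of~\cite{FN,CH}, whenever they are uniformly stable with the no-slip condition. The projections are those of Lemma~\ref{lm:smooth}, whose proof is valid for $m=0$, and pressure bubbles give (V3). If the pressure is required to vanish at the corners of $\Omega$, as in~\cite{FN}, one imposes this on $w_G$ at those vertices.
\end{example}

\subsection{Elasticity and divdiv complexes}
We treat two cases together. In the first, $m=1$, $\mathcal A$ is the symmetric gradient, and $\Sigma_\T$ is the Hu--Zhang space of degree $k\ge n+1$ in $\mathbb R^n$~\cite{Hu}. For $n=2$ it is the middle space of \eqref{eq:elas}. In the second, $n=m=2$, $\mathcal A=\nabla^2$, and $\Sigma_\T$ is the divdiv element of degree $k\ge4$ from~\cite{CHdivdiv,CH}.

Let $\mathcal A^*$ be the formal adjoint of $\mathcal A$, and let $\mathcal C$ be a constant positive definite compliance tensor. The mixed method seeks $\sigma\in\Sigma_\T$ and $u_h\in\PP_{k-m}(\T)$ with
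\begin{equation}\label{eq:mixed}
(\mathcal C\sigma,\tau)-(u_h,\mathcal A^*\tau)=0,\qquad(\mathcal A^*\sigma,v_h)=(f,v_h)
\end{equation}
for all $\tau\in\Sigma_\T$ and $v_h\in\PP_{k-m}(\T)$. Define
$$
|v|_{m,\T}^2=\sum_T\|\nabla^mv\|_T^2+\sum_F\sum_{a<m}h_F^{2(a-m)+1}\|[\nabla^av]\|_F^2,
$$
where $h_F$ is the diameter of $F$, and the jump on a boundary facet is the trace. We use the known inequality
\begin{equation}\label{eq:infsup}
|v_h|_{m,\T}\lesssim\sup_{0\ne\tau\in\Sigma_\T}\frac{(v_h,\mathcal A^*\tau)}{\|\tau\|}\quad\text{for }v_h\in\PP_{k-m}(\T).
\end{equation}
See~\cite{CHH}, with the discrete Korn inequality of~\cite{Brenner}, for the first case, and~\cite{CHdivdiv} for the second.

To bring \eqref{eq:mixed} into our framework we use a moment-preserving smoother, as in~\cite{VZ}. Let $I^c$ be the projection of Lemma~\ref{lm:smooth} onto the Lagrange ($m=1$) or Argyris ($m=2$) space of degree $p$. Let $b_T$ be the product of the barycentric coordinates of $T$, extended by zero. Define
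$$
E:\PP_p(\T)\to H_0^m(\Omega),\qquad Ev=I^cv+\sum_Tb_T^mq_T,
$$
where $q_T\in\PP_p$ is determined by $Q_pEv=v$. Then $EQ_p$ is a projection onto $E\PP_p(\T)$. It inherits (V1) and (V2) from $I^c$. Local equivalence of norms gives
\begin{equation}\label{eq:E}
\|\nabla^mEv\|\simeq|v|_{m,\T},\qquad\|Ev-v\|_T\simeq h_T^{p+1}\|\nabla^{p+1}Ev\|_T .
\end{equation}

Take $p=k+m$, and write $v^\perp=(Q_p-Q_{k-m})v$. Following the idea of Stenberg~\cite{Stenberg}, define $u^*\in\PP_p(\T)$ elementwise by $Q_{k-m}u^*=u_h$ and
\begin{equation}\label{eq:post}
(\mathcal Au^*-\mathcal C\sigma,(1-Q_0)\mathcal Av^\perp)_T=0\quad\text{for all }v\in\PP_p.
\end{equation}
If $\mathcal Av^\perp$ is constant, then $v^\perp\in\PP_m\subset\PP_{k-m}$, so $v^\perp=0$. Hence \eqref{eq:post} is a coercive problem for $(u^*)^\perp$.

\begin{corollary}
The conclusions of Theorem~\ref{th:main} hold for the mixed methods \eqref{eq:mixed}, with the estimator \eqref{eq:eta} evaluated at $(\sigma,Eu^*)$.
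\end{corollary}
\begin{proof}
Let $X=L^2(\Omega;\mathbb S)\times H^m_0$, where $\mathbb S$ denotes the symmetric matrices. Let $V_\T=\Sigma_\T\times E\PP_p(\T)$, and take $(p_1,p_2)=(k,p)$ and $(t_1,t_2)=(m-1,2m-1)$. The space $\Sigma_\T$ contains all $C^{m-1}$ symmetric tensors in $\PP_k(\T)$, and its interior DoFs include the means. So its nodal projection satisfies (V1)--(V3). Put
\begin{align*}
b\big((\sigma,u),(\tau,v)\big)&=(\mathcal C\sigma-\mathcal Au,\tau)+(\sigma,\mathcal Av),\\
s_T\big((\sigma,u),(\tau,v)\big)&=(\mathcal AQ_pu-\mathcal C\sigma,(1-Q_0)\mathcal Av^\perp)_T+(f-Q_{k-m}f,v)_T.
\end{align*}
Since $\mathcal A^*\Sigma_\T\subset\PP_{k-m}(\T)$, the discrete problem is exactly \eqref{eq:mixed} and \eqref{eq:post}, with $u=Eu^*$.

This system is block triangular in $(\sigma,u_h)$ and $u^\perp$. The first block is stable by \eqref{eq:infsup} and Brezzi's theorem, and the second is coercive. By \eqref{eq:E} and scaling, $\|\nabla^mu\|\simeq|u_h|_{m,\T}+|u^\perp|_{m,\T}$. This proves (V5).

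Both terms of $s_T$ are unchanged if a polynomial in $\PP_m$ is subtracted from $v$. Moreover, by \eqref{eq:E},
\begin{align*}
\|(1-Q_0)(\mathcal AQ_pu-\mathcal C\sigma)\|_T&\lesssim h_T\|\nabla(\mathcal Au-\mathcal C\sigma)\|_T+h_T^{p+1-m}\|\nabla^{p+1}u\|_T,\\
h_T^m\|f-Q_{k-m}f\|_T&\le h_T^m\|f-\mathcal A^*\sigma\|_T .
\end{align*}
All terms on the right occur in \eqref{eq:eta}. This proves (V4).
\end{proof}

\section{Beyond Conforming Methods}\label{sec:dg}
The smoother also turns discontinuous spaces into conforming spaces that are not nested. Consider $-\Delta u=f$ with $u\in H^1_0(\Omega)$. The symmetric interior penalty method seeks $u_h\in\PP_p(\T)$, $p\ge1$, with $a(u_h,w)=(f,w)$ for all $w\in\PP_p(\T)$. Here
$$
a(v,w)=\sum_T(\nabla v,\nabla w)_T-\sum_F\int_F\Big(\{\partial_nv\}[w]+[v]\{\partial_nw\}-\frac{\zeta}{h_F}[v][w]\Big),
$$
$\{\cdot\}$ is the average, and $\zeta$ is the penalty parameter.

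\begin{corollary}
Let $\zeta$ be any number for which $a(v,v)\gtrsim|v|^2_{1,\T}$ on $\PP_p(\T)$. Then the conclusions of Theorem~\ref{th:main} hold for this method, with the indicator
\begin{equation}\label{eq:dg}
\eta_\T(T)^2=h_T^2\|f+\Delta u_h\|_T^2+h_T\|[\partial_nu_h]\|^2_{\partial T\cap\Omega}+h_T^{-1}\|[u_h]\|^2_{\partial T}.
\end{equation}
\end{corollary}
\begin{proof}
Take $V_\T=E\PP_p(\T)$ with $m=t=1$, and $b(v,w)=(\nabla v,\nabla w)$. For $v\in V_\T$ write $v^*=Q_pv$, and define
$$
s_\T(v,w)=a(v^*-v,w)+a(w^*-w,v^*)-(f,w^*-w).
$$
By the symmetry of $a$,
$$
b(v,w)+s_\T(v,w)-(f,w)=a(v^*,w^*)-(f,w^*).
$$
So $U_\T=Eu_h$, and (V5) follows from \eqref{eq:E}.

For piecewise polynomials $e$ and $z$, integration by parts gives
$$
a(e,z)=-\sum_T(e,\Delta z)_T+\sum_{F\not\subset\partial\Omega}\int_F\{e\}[\partial_nz]-\sum_F\int_F\Big(\{\partial_ne\}-\frac\zeta{h_F}[e]\Big)[z].
$$
Insert this into $s_\T$, and share each facet term equally between the adjacent elements. This defines $s_T$.

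In the first term of $s_\T$, the factor $v^*-v$ is controlled by $\mu_\T(v,\cdot)$ by \eqref{eq:E}. The other factor is $\Delta w$ or $[\partial_nw]$, which vanish for $w\in\PP_1$. In the remaining terms, the factor $w^*-w$ vanishes for $w\in\PP_1$. It is paired with $f+\Delta v^*$, $[\partial_nv^*]$ and $[v^*]=[v^*-v]$, all of which are controlled by $\eta_\T(v,\cdot)$. Scaling now gives (V4).

The same bounds show that \eqref{eq:dg} is locally dominated by \eqref{eq:eta}. Conversely, $Eu_h=u_h$ on $T$ if $[u_h]$ vanishes on all facets of the elements in $\omega^1_\T(T)$. So $h_T^{-1}\|Eu_h-u_h\|_T$ is bounded by these scaled jumps. Inverse estimates then show that the two estimators are locally equivalent.
\end{proof}

\section{Conclusion and future work}
For the problems considered here, locality, consistency and uniform stability already imply optimal adaptive convergence. The extra smoothness of the elements in~\cite{CH,HLW} therefore need not be relaxed at new vertices. It is enough that the estimator measures it, and for elements with high vertex smoothness this means including jumps of higher derivatives.

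We have assumed constant coefficients, no lower order terms, homogeneous Dirichlet conditions, square integrable data and exact solution of the discrete systems. Sections~\ref{sec:pre} and~\ref{sec:tame} make no reference to the differential equation, so an extension to other linear problems needs only new versions of the local estimates in Section~\ref{sec:local}. The contraction factor obtained from the Neumann series is very pessimistic, and it would be useful to know its true dependence on the inf-sup constant.

\begin{thebibliography}{99}
\bibitem{ABF} D.~N. Arnold, F.~Brezzi, and M.~Fortin. A stable finite element for Stokes flow. \emph{Calcolo}, 21, 1984.
\bibitem{AR} J.~Avigad and J.~Rute. Oscillation and the mean ergodic theorem for uniformly convex Banach spaces. \emph{Ergodic Theory Dynam. Systems}, 35, 2015.
\bibitem{BMS} R.~Becker, S.~Mao, and Z.~Shi. A convergent nonconforming adaptive finite element method with quasi-optimal complexity. \emph{SIAM J. Numer. Anal.}, 47, 2010.
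\bibitem{BDD} P.~Binev, W.~Dahmen, and R.~DeVore. Adaptive finite element methods with convergence rates. \emph{Numer. Math.}, 97, 2004.
\bibitem{BN} A.~Bonito and R.~H. Nochetto. Quasi-optimal convergence rate of an adaptive discontinuous Galerkin method. \emph{SIAM J. Numer. Anal.}, 48, 2010.
\bibitem{Brenner} S.~C. Brenner. Korn's inequalities for piecewise $H^1$ vector fields. \emph{Math. Comp.}, 73, 2004.
\bibitem{Axioms} C.~Carstensen, M.~Feischl, M.~Page, and D.~Praetorius. Axioms of adaptivity. \emph{Comput. Math. Appl.}, 67, 2014.
\bibitem{CarHu} C.~Carstensen and J.~Hu. Hierarchical Argyris finite element method for adaptive and multigrid algorithms. \emph{Comput. Methods Appl. Math.}, 21, 2021.
\bibitem{CKNS} J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert. Quasi-optimal convergence rate for an adaptive finite element method. \emph{SIAM J. Numer. Anal.}, 46, 2008.
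\bibitem{CHH} L.~Chen, J.~Hu, and X.~Huang. Fast auxiliary space preconditioners for linear elasticity in mixed form. \emph{Math. Comp.}, 87, 2018.
\bibitem{CHdivdiv} L.~Chen and X.~Huang. Finite elements for divdiv-conforming symmetric tensors. arXiv:2005.01271, 2020.
\bibitem{CH} L.~Chen and X.~Huang. Finite element complexes in two dimensions. arXiv:2206.00851, 2022.
\bibitem{CNX} L.~Chen, R.~H. Nochetto, and J.~Xu. Optimal multilevel methods for graded bisection grids. \emph{Numer. Math.}, 120, 2012.
\bibitem{Dorfler} W.~D\"orfler. A convergent adaptive algorithm for Poisson's equation. \emph{SIAM J. Numer. Anal.}, 33, 1996.
\bibitem{Dorr} J.~R. Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.}, 95, 1985.
\bibitem{FN} R.~S. Falk and M.~Neilan. Stokes complexes and the construction of stable finite elements with pointwise mass conservation. \emph{SIAM J. Numer. Anal.}, 51, 2013.
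\bibitem{Feischl} M.~Feischl. Inf-sup stability implies quasi-orthogonality. \emph{Math. Comp.}, 91, 2022.
\bibitem{GN} J.~Guzm\'an and M.~Neilan. Inf-sup stable finite elements on barycentric refinements producing divergence-free approximations in arbitrary dimensions. \emph{SIAM J. Numer. Anal.}, 56, 2018.
\bibitem{HRS} R.~Hagen, S.~Roch, and B.~Silbermann. \emph{$C^*$-Algebras and Numerical Analysis}. Marcel Dekker, 2001.
\bibitem{Hu} J.~Hu. Finite element approximations of symmetric tensors on simplicial grids in $\mathbb R^n$: the higher order case. \emph{J. Comput. Math.}, 33, 2015.
\bibitem{HLW} J.~Hu, T.~Lin, and Q.~Wu. A construction of $C^r$ conforming finite element spaces in any dimension. \emph{Found. Comput. Math.}, 24, 2024.
\bibitem{HLWY} J.~Hu, T.~Lin, Q.~Wu, and B.~Yuan. The sharpness condition for constructing a finite element from a superspline. arXiv:2407.03680, 2024.
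\bibitem{HuMa} J.~Hu and R.~Ma. Partial relaxation of $C^0$ vertex continuity of stresses of conforming mixed finite elements for the elasticity problem. \emph{Comput. Methods Appl. Math.}, 21, 2021.
\bibitem{HSX} J.~Hu, Z.~Shi, and J.~Xu. Convergence and optimality of the adaptive Morley element method. \emph{Numer. Math.}, 121, 2012.
\bibitem{KG} C.~Kreuzer and E.~H. Georgoulis. Convergence of adaptive discontinuous Galerkin methods. \emph{Math. Comp.}, 87, 2018.
\bibitem{Stenberg} R.~Stenberg. Postprocessing schemes for some mixed finite elements. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.}, 25, 1991.
\bibitem{Stev07} R.~Stevenson. Optimality of a standard adaptive finite element method. \emph{Found. Comput. Math.}, 7, 2007.
\bibitem{Stev08} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. \emph{Math. Comp.}, 77, 2008.
\bibitem{VZ} A.~Veeser and P.~Zanotti. Quasi-optimal nonconforming methods for symmetric elliptic problems. III. Discontinuous Galerkin and other interior penalty methods. \emph{SIAM J. Numer. Anal.}, 56, 2018.
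\bibitem{Verfurth} R.~Verf\"urth. \emph{A Posteriori Error Estimation Techniques for Finite Element Methods}. Oxford University Press, 2013.
\end{thebibliography}
\end{document}
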